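# Irreducible simply connected four-manifolds need not be almost complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed, simply connected, irreducible smooth four-manifolds with $b^+$ and $b^-$ both even and with $2\chi+3\sigma<0$. This answers two problems in Stern's survey of the classification question. The smallest example is the sum of two K3 surfaces along $\mathbb{RP}^3$, whose irreducibility was posed there as a test case. The examples have no Seiberg–Witten monopole classes. We detect them by a $\mathbb Z/2$-valued invariant, the spin bordism class of a one-dimensional instanton moduli space.

## 1. Introduction

All four-manifolds are smooth and oriented. A closed four-manifold is *irreducible* if in every connected sum decomposition one summand is a homotopy sphere. A closed simply connected four-manifold has an almost complex structure compatible with its orientation if and only if $b^+$ is odd.

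### Previous results

Kotschick [Ko] constructed irreducible four-manifolds with $\pi_1=\mathbb Z/2$ and with $b^+$ and $b^-$ both even and positive. They are not almost complex for either orientation. His covering argument has since been applied much more widely, for example in [BSS], but it requires a nontrivial fundamental group.

Kotschick left open the conjecture that every simply connected four-manifold is a connected sum of symplectic manifolds, with both orientations allowed. Szabó [Sz] disproved it, and Fintushel and Stern [FS3] gave many more counterexamples. Their irreducibility is proved using nonzero Seiberg–Witten invariants, so they are still almost complex.

To my knowledge, every simply connected four-manifold previously known to be irreducible, other than a homotopy sphere, is almost complex for some orientation and satisfies $2\chi\ge 3|\sigma|$. Stern [St, Problems 1 and 5] asks whether a simply connected irreducible manifold can have even $b^+$, and whether it can have $2\chi+3\sigma<0$.

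He also proposes a test case. Let $S_i\subset Z_i$, $i=1,2$, be embedded spheres of square $-2$ in closed four-manifolds. Remove their tubular neighbourhoods and glue the complements by the orientation-reversing diffeomorphism of $\mathbb{RP}^3$. Denote the result by $Z_1\#_2Z_2$. Stern points out that it is unknown whether $K3\#_2K3$ is irreducible.

### New results

Let $E(n)$ be the simply connected minimal elliptic surface without multiple fibres and with Euler characteristic $12n$. Thus $E(2)=K3$.

**Theorem A.** *Let $2\le m\le n$ be even integers, and write $m+n=2k$. For the spheres specified in Section 5, the manifold $X_{m,n}=E(m)\#_2E(n)$ has the following properties.*

1. *It is homeomorphic to $(4k-2)\mathbb{CP}^2\#(20k-4)\overline{\mathbb{CP}}{}^2$. In particular, it is simply connected, it is not almost complex for either orientation, and $2\chi+3\sigma=-2$.*
2. *It is irreducible.*
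3. *Different pairs $(m,n)$ give non-diffeomorphic manifolds.*
4. *For either orientation and every $\mathrm{spin}^c$ structure, there is a metric for which the Seiberg–Witten equations have no solution.*

Thus $K3\#_2K3$, which has $(b^+,b^-)=(6,36)$, is irreducible. The conjecture in [Ko] remains false when "symplectic" is weakened to "almost complex", even if arbitrary definite summands are allowed.

The inequality $\chi\ge\frac32|\sigma|$ also fails for irreducible simply connected manifolds. Our examples are not spin, so they do not affect the spin version of the $3/2$-conjecture or the $11/8$-conjecture. By part 4, their Bauer–Furuta invariants all vanish.

### Method and credits

For $b^+(X)\equiv2\pmod4$ we define an invariant $\eta(X,w)\in\mathbb Z/2$ from a one-dimensional moduli space of $SO(3)$ instantons with $w_2=w$. It vanishes on a connected sum if $w$ is nonzero on both summands, essentially because the gluing parameter across $S^3$ is the three-dimensional group $SO(3)$. Across $\mathbb{RP}^3$ the gluing parameter is $O(2)$, and we show that the resulting circles carry the non-bounding spin structure.

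The model for this is Bauer's computation for $K3\#K3$ in Seiberg–Witten theory [Ba1], together with its spin bordism interpretation by Sasahira [Sa1]. Different torsion instanton invariants, defined by a degree-one cohomology class, are due to Fintushel and Stern [FS1]. Sasahira [Sa2] studied them under splittings along lens spaces. The obstruction to spin structures on instanton moduli spaces of almost complex manifolds is discussed in [KMMTZ, §4.2].

We quote the standard compactness, transversality and gluing theorems for instantons, and the Donaldson invariants of $E(n)$. They are stated in Sections 2 and 4.1.

## 2. Instantons on closed manifolds

We identify $H_2$ and $H^2$ of a closed four-manifold by Poincaré duality. An *instanton* is an anti-self-dual connection on an oriented Euclidean bundle $E$ of rank three. Its Chern–Weil integral $p(A)=\int p_1(A)$ is a negative constant times its energy.

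On a simply connected manifold, holonomy groups are connected. So if $w_2(E)\ne0$, no connection is flat, and the stabilizer of a connection in $\operatorname{Aut}E$ is either trivial or $SO(2)$. We call the connection *irreducible* or *reducible* accordingly.

The following facts are in [DK, Chapters 4, 5 and 9]. Let $X$ be closed and simply connected. Bundles are classified by $w=w_2(E)$ and $p=p_1(E)$, subject to $p\equiv w^2\pmod4$. Here $w^2$ is computed with any integral lift. The operator
$$D_A=d_A^*\oplus d_A^+:\Omega^1(E)\longrightarrow\Omega^0(E)\oplus\Omega^+(E)$$
has index
$$d=-2p-3(1+b^+(X)).\tag{1}$$
These operators form a family over the space $\mathcal B^*$ of irreducible connections modulo gauge.

Suppose $w\neq0$, $b^+\ge2$ and $d\in\{0,1\}$. Call a metric *good* if every instanton with $w_2=w$ and $p_1\ge p$ is irreducible and has $D_A$ onto. Generic metrics are good. For a good metric, (1) excludes instantons with $p_1>p$. By Uhlenbeck compactness, the moduli space $M\subset\mathcal B^*$ is then a closed $d$-manifold. A generic path between two good metrics gives a compact cobordism of irreducible instantons.

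For a closed simply connected $Z$ with odd $b^+\ge3$ and for $0\ne u\in H^2(Z;\mathbb Z/2)$, let $\gamma(Z,u)\in\mathbb Z/2$ count the points of the zero-dimensional moduli space with $w_2=u$. Put $\gamma(Z,u)=0$ if no such bundle has $d=0$.

Let $F$ be the fibre class of $E(n)$ and $Q$ its intersection form. The Donaldson series associated with an integral lift of $u$ is $\pm e^{Q/2}\cosh^{n-2}F$ if $u\cdot F$ is odd, and $\pm e^{Q/2}\sinh^{n-2}F$ otherwise [KM2, FS2]. Taking constant terms gives, for even $n$ and $u\ne0$,
$$\gamma(E(n),u)=1\iff u^2\equiv n\ (\mathrm{mod}\ 4)\ \text{ and }\ \big(n=2\ \text{ or }\ u\cdot F=1\big).\tag{2}$$

## 3. The invariant

In this section $X$ is closed and simply connected, with $b^+(X)\equiv2\pmod4$. Put
$$p=-2-\tfrac32b^+(X).$$
Then $p$ is odd and (1) gives $d=1$. Fix $w$ with $w^2\equiv p\pmod4$. In particular $w\ne0$.

**Lemma 3.1.** *The index bundle of $D$ over $\mathcal B^*$ is orientable. Its class $w_2$ vanishes on every closed oriented surface mapping to $\mathcal B^*$.*

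*Proof.* A map from a compact connected space $\Sigma$ to $\mathcal B^*$ gives an $SO(3)$ bundle $\mathbb E\to\Sigma\times X$. The index $\operatorname{Ind}_X\in KO(\Sigma)$ depends only on $\mathbb E$. Let $\xi=\mathbb E|_{\Sigma\times\{x_0\}}$.

Put $X'=X\#\mathbb{CP}^2$, and pull $\mathbb E$ back by the map $X'\to X$ that collapses the new summand to $x_0$. Excision for families [AS; DK, §7.1] gives
$$\operatorname{Ind}_{X'}+\operatorname{Ind}_{S^4}=\operatorname{Ind}_X+\operatorname{Ind}_{\mathbb{CP}^2},$$
where the families on $S^4$ and $\mathbb{CP}^2$ are the untwisted operators tensored with $\xi$. Their indices are $-\xi$ and $-2\xi$. Therefore
$$\operatorname{Ind}_X=\operatorname{Ind}_{X'}+\xi.\tag{3}$$

Since $b^+(X')$ is odd, $X'$ has an almost complex structure. This identifies the symbol of $d^*\oplus d^+$ with the real symbol underlying
$$\bar\partial^*\oplus\bar\partial:\Omega^{0,1}\to\Omega^{0,0}\oplus\Omega^{0,2}.$$
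So $-\operatorname{Ind}_{X'}$ is the realification of the index $I\in K(\Sigma)$ of the Dolbeault operator twisted by $\mathbb E\otimes\mathbb C$. With (3), this proves orientability.

Now let $\Sigma$ be a closed oriented surface. Let $C\subset X'$ be a connected oriented surface dual to $c_1(X')$. In degrees at most six, $\operatorname{ch}(\mathbb E\otimes\mathbb C)=3+p_1(\mathbb E)$. The families index theorem gives
$$c_1(I)[\Sigma]=\tfrac12\,p_1(\mathbb E)[\Sigma\times C].$$
As $H^1(X';\mathbb Z/2)=0$, we have $w_2(\mathbb E)=w_2(\xi)\times1+1\times w$. Its restriction to $\Sigma\times C$ therefore has an integral lift of square $2ab$, where
$$a\equiv w_2(\xi)[\Sigma],\qquad b\equiv w\cdot c_1(X')\equiv w^2\equiv1\pmod2.$$
Hence $p_1(\mathbb E)[\Sigma\times C]\equiv2ab\pmod4$, and $c_1(I)[\Sigma]\equiv a\pmod 2$. By (3), $w_2(\operatorname{Ind}_X)[\Sigma]=a+a=0$. ∎

Fix an orientation of the index bundle. Since the space of metrics is contractible, the lemma also applies when the metric varies.

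Let $\Sigma$ be a compact oriented surface parametrizing metrics and points of $\mathcal B^*$, and suppose $D$ is onto along $\partial\Sigma$. Choose an oriented vector bundle $U\to\Sigma$ and a map $\psi$ from $U$ to the target of $D$ such that $D+\psi$ is onto everywhere. Then $K=\ker(D+\psi)$ is an oriented vector bundle. Along $\partial\Sigma$ there is an exact sequence
$$0\to\ker D\to K\to U\to0,$$
in which $\ker D$ is an oriented line. So a trivialization of $U|_{\partial\Sigma}$ determines one of $K|_{\partial\Sigma}$, up to homotopy. Using these trivializations to define relative Stiefel–Whitney classes, set
$$\nu(\Sigma)=\big(w_2(K)+w_2(U)\big)[\Sigma,\partial\Sigma]\in\mathbb Z/2.$$

Changing the trivialization of $U$ changes both terms equally. Enlarging $U$ to $U\oplus U'$ replaces $K$ by $K\oplus U'$, and any two choices of $(U,\psi)$ have a common enlargement. Thus $\nu$ is independent of these choices. It is also unchanged by reversing the orientation of the index bundle. It is additive when surfaces are glued along boundary circles, and it vanishes on closed oriented surfaces by Lemma 3.1.

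**Definition.** Let $M$ be the oriented moduli space of a good metric. Suppose $[M]=0$ in $H_1(\mathcal B^*;\mathbb Z)$. Choose a compact oriented surface $\Sigma\to\mathcal B^*$ with boundary $M$, and put
$$\eta(X,w)=|\pi_0(M)|+\nu(\Sigma)\in\mathbb Z/2.$$
If $[M]\neq0$, we leave $\eta$ undefined; this case will not occur below. If $w^2\not\equiv p\pmod 4$, put $\eta(X,w)=0$.

Informally, $\eta$ counts the components of $M$ on which a spin structure of the index bundle induces the non-bounding spin structure.

**Proposition 3.2.** *Whether $\eta(X,w)$ is defined, and its value, depend only on the oriented smooth manifold $X$ and the class $w$.*

*Proof.* Let $M_0$ and $M_1$ be the moduli spaces of two good metrics. Let $W$ be the compact surface obtained from a generic path between them. Its tangent bundle is $\ker(D+\psi)$, where $U=\mathbb R$ and $\psi$ is the derivative of the equation along the path. So $W$ is an oriented cobordism, and $[M_0]=[M_1]$.

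The boundary trivialization of $K=TW$ consists of a tangent and a normal vector to $\partial W$. By the Poincaré–Hopf theorem and orientability,
$$\nu(W)\equiv\chi(W)\equiv|\pi_0(M_0)|+|\pi_0(M_1)|\pmod2.$$
If $\Sigma_i$ bounds $M_i$, then $\Sigma_0\cup W\cup(-\Sigma_1)$ is closed and oriented. Hence $\nu(\Sigma_0)+\nu(W)+\nu(\Sigma_1)=0$, which proves the claim. ∎

**Proposition 3.3.** *If $X=P_1\#P_2$ and $w$ is nonzero on both summands, then $\eta(X,w)=0$.*

*Proof.* Choose generic metrics on the $P_i$. Choose a sequence of metrics on $X$ agreeing with them outside balls that shrink to the connected sum points. Suppose infinitely many of these metrics admit an instanton with $w_2=w$ and $p_1\ge p$.

Uhlenbeck compactness and removal of singularities give instantons $A_i$ on $P_i$, with $w_2=w|_{P_i}$ and $p(A_1)+p(A_2)\ge p$. By (1), their indices satisfy
$$d_1+d_2+3\le1.$$
If $b^+(P_i)>0$, genericity gives $d_i\ge0$. If $b^+(P_i)=0$, then $p(A_i)\le-1$ because $A_i$ is not flat, so $d_i\ge-1$. At least one summand has $b^+>0$. Thus $d_1+d_2+3\ge2$, a contradiction.

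So some metric on $X$ has no such instantons. It is good and its moduli space is empty. ∎

## 4. A product formula along $\mathbb{RP}^3$

Let $S$ be a sphere of square $-2$ in a closed four-manifold $Z$. Call $(Z,S)$ *admissible* if:

- $Z\setminus S$ is simply connected;
- $b^+(Z)\equiv3\pmod4$;
- $S^\perp\subset H_2(Z;\mathbb Z)$ contains a hyperbolic plane.

Given two admissible pairs, write $Z_i=V_i\cup N_i$, where $N_i$ is a tubular neighbourhood of $S_i$. Put
$$Y=\mathbb{RP}^3,\qquad X=Z_1\#_2Z_2=V_1\cup_YV_2.$$
Then $X$ is simply connected, and
$$b^+(X)=b^+(Z_1)+b^+(Z_2),\qquad b^-(X)=b^-(Z_1)+b^-(Z_2)-2.\tag{4}$$

Let $\tau\in H^2(X;\mathbb Z/2)$ be dual to $\mathbb{RP}^2\subset Y$. By Mayer–Vietoris, $\tau$ is the unique nonzero class that vanishes on both $V_i$. A class $w$ is nonzero on $Y$ exactly when $w\cdot\tau=1$. In that case $w|_{V_i}$ has two extensions $u_i$ and $u_i+S_i$ to $Z_i$, and $u_i\cdot S_i=1$.

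**Theorem B.** *For admissible pairs and $w\cdot\tau=1$, the invariant $\eta(X,w)$ is defined and*
$$\eta(X,w)=\gamma(Z_1,u_1)\,\gamma(Z_2,u_2).$$

### 4.1. Analytic facts

Give $Y$ the round metric. It has a unique flat $SO(3)$ connection $\alpha$ with $w_2\ne0$. The holonomy of $\alpha$ is $\operatorname{diag}(1,-1,-1)$, its stabilizer is $O(2)$, and
$$H^0(Y;\alpha)=\mathbb R,\qquad H^1(Y;\alpha)=0.$$

We use the following standard results for a nondegenerate flat limit. See [D, Chapters 3–5], especially §§3.3 and 4.4, as well as [MMR] and [HK, §2]. For $\mathbb{RP}^3$, the nonlinear gluing theorem is also the $\mathbb Z/2$-equivariant form of the connected sum theorem in [DK, §§7.2–7.3].

In this subsection $V,V_1,V_2$ are arbitrary compact simply connected four-manifolds with boundary $Y$. All bundles have $w_2|_Y\ne0$. Write $\widehat V=V\cup([0,\infty)\times Y)$, and fix a small $\delta>0$.

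**(A1) Index and transversality.** A finite-energy instanton $A$ on $\widehat V$ converges exponentially to $\alpha$ in a suitable gauge. On Sobolev spaces with weight $e^{\delta t}$, the operator $D_A$ is Fredholm of index
$$d(A)=-2p(A)-3(1+b^+(V))+1.\tag{5}$$
The last term is the boundary correction $\frac12(3-h_\alpha-\rho_\alpha)$. Here $h_\alpha=1$, and $\rho_\alpha=0$ because $(Y,\alpha)$ has an orientation-reversing symmetry.

The cokernel is $H^0_A\oplus H^2_A$, consisting of the parallel sections and the closed self-dual $L^2$ forms with values in $E$. We call $A$ *regular* if $H^2_A=0$. With weight $e^{-\delta t}$, the index is $d(A)+1$ and the cokernel is no larger.

After a generic compactly supported change of metric, all irreducible instantons are regular. If $b^+(V)>0$, there are also no reducible ones, and the index-zero instantons with a given $w_2=u$ form a finite set $\mathcal I(V,u)$.

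**(A2) Compactness.** Join $V_1$ and $V_2$ by a neck of length $\ell$. Consider instantons on a fixed bundle $E$, with $\ell\to\infty$. A subsequence converges modulo gauge, locally away from finitely many points, to finite-energy instantons $A_i$ on $\widehat V_i$. They have $w_2=w_2(E)|_{V_i}$, and
$$p(A_1)+p(A_2)\ge p_1(E).$$
By (1) and (5), this says
$$d(A_1)+d(A_2)+1\le d(E).\tag{6}$$

**(A3) Gluing.** Let $A_1,A_2$ be regular. Suppose $A_1$ is irreducible of index $0$, and $A_2$ is either irreducible of index $0$ or reducible of index $-1$. Let $\Gamma\subset O(2)$ be the stabilizer of $A_2$.

For large $\ell$, gluing embeds $O(2)/\Gamma$ in the space of isomorphism classes of irreducible regular instantons on the closed manifold. The parameter $\theta$ gives an instanton on $E_1\cup_\theta E_2$. Different pairs give disjoint images. A sequence as in (A2), with limit $(A_1,A_2)$ and equality in (6), eventually lies in the corresponding image.

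Let $A_i^R$ be obtained by cutting $A_i$ off to $\alpha$ on $R\le t\le R+1$. When both $A_i$ are irreducible, the glued instantons have the form
$$A_1^R\#_\theta A_2^R+a_\theta,$$
continuously in $\theta$. The quantity $\sup_\theta\|a_\theta\|_{C^0}$ is arbitrarily small if first $R$ and then $\ell$ is taken large.

**(A4) Linear gluing.** Let $B_i$ be connections on $\widehat V_i$ equal to $\alpha$ outside a compact set. Use weight $e^{\delta t}$ on $\widehat V_1$ and $e^{-\delta t}$ on $\widehat V_2$. After rescaling, these fit together to a weight on the closed manifold. Suppose that $D_{B_2}$ is onto, and that $D_{B_1}$ is onto modulo a finite-dimensional space $U$ of compactly supported sections.

Then, for large $\ell$, the operator $D=D_{B_1\#_\theta B_2}$ is onto modulo $U$. It has a right inverse modulo $U$ whose weighted norm is bounded in terms of those on the two pieces. Cutting off and projecting orthogonally gives an isomorphism
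$$D_{B_1}^{-1}(U)\oplus\ker D_{B_2}\ \cong\ D^{-1}(U).\tag{7}$$
This isomorphism is continuous in compact families and natural under isomorphisms of the data. It intertwines the maps to $U$ up to an error tending to zero as $\ell\to\infty$.

This is the ordinary linear gluing theorem for an invertible operator on the cross-section: conjugating by the weight shifts that operator by $\delta$ and so makes it invertible.

### 4.2. The moduli space

**Lemma 4.1.** *Changing the component of $\theta\in O(2)$ changes $w_2(E_1\cup_\theta E_2)$ by the Mayer–Vietoris coboundary of the generator of $H^1(Y;\mathbb Z/2)$.*

*Proof.* An element $r\in O(2)\setminus SO(2)$ is a half-turn about an axis perpendicular to the axis of the holonomy of $\alpha$. The lifts of these two half-turns to $SU(2)$ anticommute. So the obstruction to lifting the automorphism $r$ of $\alpha$ to an $SU(2)$-valued gauge transformation is the generator of $H^1(Y;\mathbb Z/2)$. Regluing by an automorphism changes $w_2$ by the coboundary of this obstruction. ∎

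Return to the setting of Theorem B, with generic metrics on the $\widehat V_i$. Put $\mathcal I_i=\mathcal I(V_i,w|_{V_i})$.

**Lemma 4.2.** *We have $|\mathcal I_i|\equiv\gamma(Z_i,u_i)\pmod2$. If $\mathcal I_i\ne\emptyset$, then*
$$u_i^2\equiv-\tfrac32(1+b^+(Z_i))\pmod4.$$

*Proof.* We glue in the abelian instanton on $\widehat N_i$, as in [Kr]. The reducible instantons on $\widehat N_i$ with $w_2\ne0$ live on bundles $\mathbb R\oplus L$ with $c_1(L)\cdot S_i=j$ odd. There is one for each $|j|$. It has $p=-j^2/2$, and so has index $j^2-2$ by (5). Let $A_N$ be the one with $|j|=1$.

We can choose the metric so that $A_N$ is regular. For the Eguchi–Hanson metric, $\Lambda^+$ is flat and the scalar curvature vanishes. The Weitzenböck formula shows that an element of $H^2_{A_N}$ is parallel, hence zero since it is in $L^2$. The space $H^2_{A_N}$ is conformally invariant, and the Eguchi–Hanson metric is conformal to one converging exponentially to the round cylinder. Regularity is an open condition. It therefore persists when we make the metric exactly cylindrical far out, and then perturb it slightly so that all irreducible instantons are regular.

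Now every instanton on $\widehat V_i$ with the given $w_2$ has index at least $0$. The same holds on $\widehat N_i$, except for $A_N$, whose index is $-1$.

Stretch the neck in $Z_i$. By (6), bundles with $w_2=u_i$ and negative index have no instantons when $\ell$ is large. On a bundle of index zero, every limit is a pair $(A,A_N)$ with $A\in\mathcal I_i$, and equality holds in (6).

Conversely, (A3) glues each such pair to two index-zero instantons, parametrized by $O(2)/SO(2)$. By Lemma 4.1, one has $w_2=u_i$ and the other has $w_2=u_i+S_i$. So the stretched metric is good, and its moduli space for $u_i$ is in bijection with $\mathcal I_i$. Both assertions follow. ∎

**Lemma 4.3.** *For large $\ell$, the metric on $X$ is good. The one-dimensional moduli space with $w_2=w$ consists of one gluing circle for each element of $\mathcal I_1\times\mathcal I_2$.*

*Proof.* Both limits in (A2) have nonnegative index. So (6) excludes bundles of negative index. For $d(E)=1$, it forces both limits to have index zero, with equality in (6). By (A3), each pair contributes a copy of $O(2)$ consisting of regular instantons, and there are no other instantons. By Lemma 4.1, one of the two circles has $w_2=w$ and the other has $w_2=w+\tau$. ∎

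If no bundle with $w_2=w$ has index one, this argument shows that $\mathcal I_1\times\mathcal I_2$ is empty. Both sides of Theorem B are then zero.

### 4.3. The spin structure on a gluing circle

Fix $(A_1,A_2)\in\mathcal I_1\times\mathcal I_2$. We will contract its gluing circle in $\mathcal B^*$ by deforming $A_1^R$ to a reducible connection. The connections in this deformation need not be instantons.

**Lemma 4.4.** *The bundle $E_1$ carries a reducible connection $B_0$ equal to $A_1^R$ outside a compact set.*

*Proof.* Write $S=S_1$ and $p_Z=-\frac32(1+b^+(Z_1))$. By Lemma 4.2, $u_1^2\equiv p_Z\pmod4$. We first find an integral lift $c$ of $u_1$ with
$$c\cdot S=1,\qquad c^2=p_Z.$$

Write $H_2(Z_1;\mathbb Z)=\Lambda\oplus\langle e,f\rangle$, where $e^2=f^2=0$, $e\cdot f=1$ and $S\in\Lambda$. Since $S$ is primitive, $u_1$ has a lift $x+ae+bf$ with $x\in\Lambda$, $x\cdot S=1$ and $a,b\in\{0,1\}$.

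If $a=1$, changing $b$ by even integers changes the square by arbitrary multiples of $4$, and we obtain $c$. The case $b=1$ is symmetric.

If $a=b=0$, the lifts $x+2e+2jf$ have squares $x^2+8j$. So it suffices to be able to change $x^2$ by $4$ modulo $8$. The mod $2$ linear form $y\mapsto x\cdot y+y^2$ on $\Lambda$ takes the value $1$ on $S$. It is therefore neither zero nor the form $y\mapsto S\cdot y$. Choose $y$ with $S\cdot y$ even and $x\cdot y+y^2$ odd. After subtracting an even multiple of $x$, we have $S\cdot y=0$. Replacing $x$ by $x+2y$ makes the required change.

Now let $L\to\widehat V_1$ have first Chern class $c|_{V_1}$, and give it a connection that is flat on the end. The induced connection on $E'=\mathbb R\oplus L$ is isomorphic to $\alpha$ on the end. Its Chern–Weil integral is
$$(c+S/2)^2=p_Z+\tfrac12=p(A_1)=p(A_1^R),$$
where the second equality is (5).

Choose a parallel isomorphism $E'\to E_1$ on the end. The obstructions to extending it inward lie in $H^2(V_1,Y;\mathbb Z/2)$ and $H^4(V_1,Y;\pi_3SO(3))$. The first maps to $w_2(E')+w_2(E_1)=0$ in $H^2(V_1;\mathbb Z/2)$, so it comes from $H^1(Y;\mathbb Z/2)$. As in Lemma 4.1, we can remove it by composing with an element of $O(2)$. The remaining integer obstruction is, up to sign, a quarter of the difference of the Chern–Weil integrals, so it vanishes. Transport the connection from $E'$ to $E_1$. ∎

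**Lemma 4.5.** *For large $\ell$, each gluing circle bounds a disc $\Delta\to\mathcal B^*$ with*
$$\nu(\Delta)\equiv\tfrac12\big(1+b^+(Z_1)\big)\pmod2.$$

*Proof.* We use the weights of (A4) throughout.

*Step 1: replace the instantons by cut-off connections.* By (A1), $D_{A_1}$ is invertible, and $D_{A_2}$ is onto with one-dimensional kernel. The operators $D_{A_i^R}$ converge to these in norm as $R\to\infty$. By (A4), the operators of $A_1^R\#_\theta A_2^R$ have right inverses bounded independently of $\theta$, of large $R$, and of sufficiently large $\ell$.

Adding $a_\theta$ changes the operator by a term of order zero. Its operator norm is at most a constant times $\|a_\theta\|_{C^0}$, independently of the weight. By (A3), we can thus fix $R$ so that, for all large $\ell$, the operator $D$ is onto along the entire homotopy
$$A_1^R\#_\theta A_2^R+s\,a_\theta,\qquad0\le s\le1.$$
In particular, these connections are irreducible. The homotopy has $\nu=0$, as one sees by taking $U=0$.

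It remains to treat the circle $A_1^R\#_\theta A_2^R$. By changing the identification of $E_2$ on the end, we may assume that $\theta$ runs over $SO(2)$.

*Step 2: construct the disc.* Take $B_0$ from Lemma 4.4 and put $B_s=(1-s)B_0+sA_1^R$. Consider the family
$$B_s\#_\theta A_2^R,\qquad(s,\theta)\in[0,1]\times SO(2).$$
All its members are irreducible, because $A_2^R$ is.

The connection $B_0$ preserves a splitting $E_1=\mathbb R\oplus L$. Its stabilizer consists of the rotations of $L$, and restricts isomorphically to $SO(2)\subset O(2)$ on the end. Hence the member at $(0,1)$ is isomorphic to the member at $(0,\theta)$. The isomorphism is a rotation $g_\theta$ of $L$ on the first side and the identity on the second. With a suitable orientation of $L$, the circle $g_\theta$ acts on $L$ with weight one.

The map to $\mathcal B^*$ therefore factors through the disc $\Delta$ obtained by collapsing $\{0\}\times SO(2)$.

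*Step 3: compute $\nu$.* Choose a finite-dimensional space $U$ of compactly supported sections on $\widehat V_1$ such that every $D_{B_s}$ is onto modulo $U$. Enlarge it to be invariant under the $g_\theta$. It remains finite-dimensional, and splits as $U^0\oplus U^L$, where $U^0$ has weight zero and $U^L$ is a complex space of weight one.

The spaces $K_s=D_{B_s}^{-1}(U)$ form a vector bundle over $[0,1]$. At $s=0$ there is a corresponding splitting $K_0=K_0^0\oplus K_0^L$. Put $K'=\ker D_{A_2^R}\cong\mathbb R$.

For large $\ell$, (7) identifies the stabilized kernel at $(s,\theta)$ with $K_s\oplus K'$. At $s=1$, its map to $U$ is close to the surjection $K_1\oplus K'\to U$, which does not depend on $\theta$. Up to homotopy, the boundary trivializations in the definition of $\nu$ are therefore the constant ones.

To pass from the annulus to $\Delta$, we identify the fibres over $\{0\}\times SO(2)$. By naturality of (7), the identifications are $g_\theta\oplus1$ on $K_0\oplus K'$ and $g_\theta$ on $U$. The two relative Stiefel–Whitney numbers are the classes of these loops in $\pi_1(SO)=\mathbb Z/2$. Scalar rotation of $\mathbb C^r$ represents $r$ modulo $2$. Thus
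$$\nu(\Delta)\equiv\dim_{\mathbb C}K_0^L-\dim_{\mathbb C}U^L=:\kappa\pmod2.$$

The integer $\kappa$ is the complex index of the $L$-summand of $D_{B_0}$. The $\mathbb R$-summand is the untwisted operator with weight $e^{\delta t}$, which has index $-1-b^+(V_1)$. The total index of $D_{B_0}$ equals that of $D_{A_1^R}$, which is zero. Hence
$$2\kappa=1+b^+(V_1)=1+b^+(Z_1).\qquad∎$$

*Proof of Theorem B.* By Lemmas 4.3 and 4.5, the moduli space consists of $|\mathcal I_1||\mathcal I_2|$ circles, each bounding a disc in $\mathcal B^*$. So $\eta(X,w)$ is defined. Since $b^+(Z_1)\equiv3\pmod4$, each disc has $\nu=0$. Therefore $\eta(X,w)=|\mathcal I_1||\mathcal I_2|$ modulo $2$, and Lemma 4.2 completes the proof. ∎

## 5. Proof of Theorem A

### 5.1. The spheres

Consider the elliptic K3 surface
$$y^2=x^3+t^5(t^2-1).$$
It has fibres of type $\widetilde E_8$ over $0$ and $\infty$, and cusp fibres over $\pm1$. The components of the two $\widetilde E_8$ fibres, together with the zero section $O$, form a tree of nineteen spheres of square $-2$.

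Their only linear relation equates the two fibres. They span a unimodular lattice
$$\Lambda_0=\langle O,T\rangle\oplus(-E_8)\oplus(-E_8)$$
of rank eighteen, where $T$ is a regular fibre. In the first $\widetilde E_8$ fibre, let $S$ be the end component of multiplicity two, and let $S'$ be its neighbour.

A circle in the base separating $\{0,1\}$ from $\{-1,\infty\}$ cuts the surface along a three-torus. Each half is $E(1)$ with a regular fibre neighbourhood removed. In this three-torus, let $F$ be the product of the base circle and an essential simple curve in the fibre that misses $O$. The torus $F$ is disjoint from the nineteen spheres and from a general fibre $T$.

Every orientation-preserving diffeomorphism of the three-torus extends over each half [GS, §8.3]. So a diffeomorphism of the K3 surface takes $T$ to $F$, and we may regard $F$ as the fibre of $E(2)$. For even $n>2$, form $E(n)$ by fibre sum with $E(n-2)$ along a parallel copy of $F$.

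Thus, for every even $n\ge2$, the manifold $E(n)$ contains the nineteen spheres and the torus $T$, all disjoint from its fibre $F$. The pair $(E(n),S)$ is admissible:

- The sphere $S'$ meets $S$ once, so the complement of $S$ is simply connected.
- We have $b^+(E(n))=2n-1\equiv3\pmod4$.
- The hyperbolic plane $\langle O,T\rangle$ is orthogonal to $S$.

Define $X=X_{m,n}$ using these pairs. Subscripts $1,2$ refer to its two sides.

### 5.2. The homeomorphism type

The discs $S_i'\cap V_i$ have boundaries representing the nonzero class of $H_1(Y;\mathbb Z)$. Together with a chain in $Y$, they give an integral class $\zeta\in H_2(X;\mathbb Z)$. Rationally,
$$\zeta=(S_1'+\tfrac12S_1)+(S_2'+\tfrac12S_2),\qquad\zeta^2=-\tfrac32-\tfrac32=-3.\tag{8}$$
So the intersection form is odd. By (4), $b^+(X)=4k-2$ and $b^-(X)=20k-4$. Freedman's theorem [Fr] gives the homeomorphism type. Finally,
$$2\chi+3\sigma=4+5b^+-b^-=-2.$$
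This proves part 1.

### 5.3. Classes with nonzero invariant

In this subsection and the next two, homology and cohomology have $\mathbb Z/2$ coefficients. Put
$$G_n=\{u\in H^2(E(n)):\ u\cdot S=u\cdot F=1,\ \ u^2\equiv n\ (\mathrm{mod}\ 4)\}.$$
By (2), $\gamma=1$ on $G_n$. For a nonempty set $G$ of classes, define
$$\mu_G(v)=\frac1{|G|}\Big|\sum_{u\in G}(-1)^{u\cdot v}\Big|.$$

**Lemma 5.1.** *The set $G_n$ has $2^{12n-5}$ elements and is invariant under adding $S$. If $v\cdot S=0$, then*
$$\mu_{G_n}(v)=\begin{cases}1&\text{if }v\in\langle S,F\rangle,\\ 2^{3-6n}&\text{if }v\cdot F=1,\\ 0&\text{otherwise.}\end{cases}$$

*Proof.* The integral intersection form of $E(n)$ is even. So $q(u)=u^2/2\bmod2$ is a quadratic refinement of the mod $2$ intersection form.

The fibre class is primitive and orthogonal to the unimodular lattice $\Lambda_0$. Hence there is a class $F'$ orthogonal to $\Lambda_0$ with $F\cdot F'=1$. This gives an orthogonal splitting
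$$H^2(E(n))=\langle S,S'\rangle\oplus\langle F,F'\rangle\oplus J,$$
where $J$ is nondegenerate of dimension $12n-6$.

The classes with $u\cdot S=u\cdot F=1$ are
$$u=S'+zS+F'+yF+x,\qquad y,z\in\mathbb Z/2,\quad x\in J.$$
For these classes, $q(u)=1+q(F')+y+q(x)$. So $G_n$ is parametrized freely by $(z,x)$, with $y=q(x)+\text{constant}$. This proves the first assertion.

If $v\cdot S=0$, then on $G_n$ we have
$$u\cdot v=(F\cdot v)\,q(x)+x\cdot v+\text{constant}.$$
If $F\cdot v=1$, the sum over $x$ is the Gauss sum of a nondegenerate quadratic form, and has absolute value $|J|^{1/2}$. If $F\cdot v=0$, the sum vanishes unless $v\perp J$. In that remaining case, $v\in\langle S,F\rangle$ and all terms agree. ∎

Let $\mathcal W_0\subset H^2(X)$ consist of the classes whose restrictions to $V_1$ and $V_2$ extend to elements of $G_m$ and $G_n$, respectively. Every such pair of restrictions agrees on $Y$, and comes from exactly two classes $w$ and $w+\tau$. Thus
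$$|\mathcal W_0|=\tfrac12|G_m||G_n|=2^{24k-11}.\tag{9}$$
Every $w\in\mathcal W_0$ has $w\cdot\tau=1$. By Theorem B, it also has $\eta(X,w)=1$.

If $v\cdot\tau=1$, invariance of $\mathcal W_0$ under adding $\tau$ gives $\mu_{\mathcal W_0}(v)=0$. If $v\cdot\tau=0$, Mayer–Vietoris shows that $v$ is represented by a sum $v_1+v_2$ of cycles in $V_1$ and $V_2$. Regarding these as classes in $E(m)$ and $E(n)$, we have $v_i\cdot S_i=0$ and
$$\mu_{\mathcal W_0}(v)=\mu_{G_m}(v_1)\,\mu_{G_n}(v_2).\tag{10}$$

**Lemma 5.2.** *The intersection form vanishes identically on $\mathcal W_0^\perp$.*

*Proof.* If $v\in\mathcal W_0^\perp$, then $\mu_{\mathcal W_0}(v)=1$. By (10) and Lemma 5.1, $v=v_1+v_2$ with $v_i\in\langle S_i,F_i\rangle$. The mod $2$ form vanishes on each of these subspaces. So for any two classes $v,v'\in\mathcal W_0^\perp$,
$$v\cdot v'=v_1\cdot v_1'+v_2\cdot v_2'=0.\qquad∎$$

### 5.4. Irreducibility

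Suppose $X=P_1\#P_2$. Write $H^2(X)=\mathcal H_1\oplus\mathcal H_2$ for the corresponding orthogonal splitting. Since $\eta=1$ on $\mathcal W_0$, Proposition 3.3 gives
$$\mathcal W_0\subset\mathcal H_1\cup\mathcal H_2.$$

By (9), we can choose $w\in\mathcal W_0$ different from both components of $\tau$ in this splitting. Then $w$ and $w+\tau$ lie in the same summand, since otherwise $\tau=w+(w+\tau)$ would be the decomposition of $\tau$. After relabelling, it follows that $\tau\in\mathcal H_1$.

Every element of $\mathcal W_0$ pairs nontrivially with $\tau$, so none lies in $\mathcal H_2$. Hence $\mathcal W_0\subset\mathcal H_1$ and $\mathcal H_2\subset\mathcal W_0^\perp$.

The form on $\mathcal H_2$ is nondegenerate by Poincaré duality, and it is zero by Lemma 5.2. Thus $\mathcal H_2=0$. Since $P_2$ is simply connected, it is a homotopy sphere. This proves part 2.

### 5.5. Distinguishing the manifolds

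The Betti numbers determine $k$, and the signature rules out orientation-reversing diffeomorphisms. Fix $k$. By Proposition 3.2, a diffeomorphism preserves the set
$$\mathcal W=\{w:\eta(X,w)=1\}.$$

A class with $w\cdot\tau=0$ is a sum of cycles in the spin manifolds $V_i$. It has even square, so it is not in $\mathcal W$. Theorem B and (2) therefore determine $\mathcal W$ completely.

If $m\ge4$, then $\mathcal W=\mathcal W_0$. By (10) and Lemma 5.1, the largest value of $\mu_{\mathcal W}$ below $1$ is $2^{3-6m}$. This determines $m$.

If $m=2$, the class $u=S'$ has $u\cdot S=1$ and $\gamma(E(2),u)=1$, but $u\cdot F=0$. So $\mathcal W$ strictly contains $\mathcal W_0$. By (9), the size of $\mathcal W$ distinguishes this case from all the others. This proves part 3.

### 5.6. Absence of monopole classes

This part is independent of the instanton argument. For the behaviour of Bauer–Furuta invariants under gluing along positively curved three-manifolds, compare [Ba2, §8].

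Let $\mathcal T\subset H_2(X;\mathbb Q)$ be the span of all embedded tori of square zero. Reflection in an embedded $(-2)$-sphere $C$ is induced by a diffeomorphism, so it preserves $\mathcal T$. Consequently, if $C$ pairs nontrivially with an element of $\mathcal T$, then $C\in\mathcal T$.

On side $i$, the seventeen spheres other than $S_i$ and $S_i'$ lie in $V_i$. They form a connected tree containing $O_i$. Since $T_i\cdot O_i=1$, all seventeen lie in $\mathcal T$. They are linearly independent, so they span the orthogonal complement of $S_i$ in $\Lambda_0\otimes\mathbb Q$. That complement contains $S_i'+\frac12S_i$. By (8), $\zeta\in\mathcal T$.

The class $c_1$ of any $\mathrm{spin}^c$ structure, for either orientation, is characteristic. It therefore pairs oddly with $\zeta$. Hence it pairs nontrivially with some embedded torus $T'$ of square zero.

We finish with the argument of Kronheimer and Mrowka [KM1]. Insert a flat neck $T'\times S^1\times[0,\ell]$ along the boundary of a tubular neighbourhood of $T'$. The $L^2$ norm of the scalar curvature is independent of $\ell$. For any Seiberg–Witten solution, the Weitzenböck formula then bounds $\|F_A^+\|_{L^2}$ independently of $\ell$. The identity
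$$\|F_A^+\|^2_{L^2}-\|F_A^-\|^2_{L^2}=4\pi^2c_1^2$$
bounds the full curvature as well.

On the other hand, integrating over the parallel copies of $T'$ in the neck gives
$$\|F_A\|^2_{L^2}\ge\varepsilon\,\ell\,(c_1\cdot T')^2$$
for a fixed $\varepsilon>0$. So there is no solution when $\ell$ is large. This proves part 4 and completes the proof of Theorem A. ∎

## References

[AS] M. F. Atiyah and I. M. Singer, *The index of elliptic operators IV, V*, Ann. of Math. 93 (1971).

[Ba1] S. Bauer, *A stable cohomotopy refinement of Seiberg–Witten invariants: II*, Invent. Math. 155 (2004).

[Ba2] S. Bauer, *Refined Seiberg–Witten invariants*, arXiv:math/0312523.

[BSS] R. İ. Baykur, A. I. Stipsicz and Z. Szabó, *Smooth structures on four-manifolds with finite cyclic fundamental groups*, arXiv:2406.09007.

[D] S. K. Donaldson, *Floer Homology Groups in Yang–Mills Theory*, Cambridge University Press, 2002.

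[DK] S. K. Donaldson and P. B. Kronheimer, *The Geometry of Four-Manifolds*, Oxford University Press, 1990.

[FS1] R. Fintushel and R. J. Stern, *2-torsion instanton invariants*, J. Amer. Math. Soc. 6 (1993).

[FS2] R. Fintushel and R. J. Stern, *Rational blowdowns of smooth 4-manifolds*, J. Differential Geom. 46 (1997).

[FS3] R. Fintushel and R. J. Stern, *Knots, links, and 4-manifolds*, Invent. Math. 134 (1998).

[Fr] M. H. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982).

[GS] R. E. Gompf and A. I. Stipsicz, *4-Manifolds and Kirby Calculus*, American Mathematical Society, 1999.

[HK] M. Hedden and P. Kirk, *Chern–Simons invariants, SO(3) instantons, and $\mathbb Z/2$-homology cobordism*, arXiv:1009.5365.

[KMMTZ] H. Kim, J. Manschot, G. W. Moore, R. Tao and X. Zhang, *Path integral derivations of K-theoretic Donaldson invariants*, arXiv:2509.23042.

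[Ko] D. Kotschick, *On irreducible four-manifolds*, arXiv:alg-geom/9504012.

[Kr] P. B. Kronheimer, *Instanton invariants and flat connections on the Kummer surface*, Duke Math. J. 64 (1991).

[KM1] P. B. Kronheimer and T. S. Mrowka, *The genus of embedded surfaces in the projective plane*, Math. Res. Lett. 1 (1994).

[KM2] P. B. Kronheimer and T. S. Mrowka, *Embedded surfaces and the structure of Donaldson's polynomial invariants*, J. Differential Geom. 41 (1995).

[MMR] J. W. Morgan, T. S. Mrowka and D. Ruberman, *The $L^2$-Moduli Space and a Vanishing Theorem for Donaldson Polynomial Invariants*, International Press, 1994.

[Sa1] H. Sasahira, *Spin structures on the Seiberg–Witten moduli spaces*, arXiv:math/0404275.

[Sa2] H. Sasahira, *Instanton Floer homology for lens spaces*, arXiv:1009.0331.

[St] R. J. Stern, *Will we ever classify simply-connected smooth 4-manifolds?*, arXiv:math/0502164.

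[Sz] Z. Szabó, *Simply-connected irreducible 4-manifolds with no symplectic structures*, Invent. Math. 132 (1998).
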